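\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fg}{\mathfrak{g}}

\begin{document}
\title[Covariants and rationality]{Covariants for $\SL_n(\CC)$ and $\Sp_{2n}(\CC)$ and rationality uniformly in the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an absolute constant $C$ with the following property. Let $G$ be $\SL_n(\CC)$ or $\Sp_{2n}(\CC)$, with $n$ arbitrary, and let $V$ be a faithful $G$-module. If the highest weight of some irreducible summand of $V$ is a sum of at least $C$ fundamental weights, then $\PP(V)/G$ and $V/G$ are rational (Theorem \ref{tMain}). The proof produces a covariant which is affine-linear along a large subspace of $V$ (Proposition \ref{pCovariant}). Its nondegeneracy is established by estimating an integral over the maximal compact subgroup (Proposition \ref{pNondegenerate}).
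\end{abstract}

\maketitle

\section{Introduction}

For $\SL_2(\CC)$ the rationality problem in invariant theory has a complete answer: by the work of Katsylo and Bogomolov \cite{Ka}, \cite{BK}, the field of invariant rational functions on any representation is purely transcendental over $\CC$.

Now let $G$ be one of the groups $\SL_n(\CC)$, $\Sp_{2n}(\CC)$. These groups are special in the sense of Serre \cite{Se}. So if $G$ acts generically freely on a representation $V$, then $V/G\times G$ is birational to $V$, and $V/G$ is stably rational. The classical problem is whether $V/G$ and $\PP(V)/G$ are themselves rational; see \cite{Do}, and \cite[\S 2.4]{Bea}. The results closest to ours are the following.
\begin{itemize}
\item
For \emph{ternary forms}, Shepherd-Barron \cite{SB} introduced the method of covariants. B\"ohning and Graf v.~Bothmer \cite{BvB2} used it to complete the proof that the moduli space of plane curves of large degree is rational. Together with Kr\"oker they reduced the open degrees to fifteen \cite{BvBK}. In the introduction of \cite{BvB2} they point out that they see no way to reach hypersurfaces in projective spaces of all dimensions.
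\item
For \emph{other representations of} $\SL_3(\CC)$, the Clebsch-Gordan formula of \cite{BvB1} makes it possible to test by computer, one representation at a time, the nondegeneracy conditions which rationality proofs require. The module $V(4,4)$ and curves of degree $34$ are treated there.
\item
For \emph{groups of arbitrary rank}, Bogomolov, B\"ohning and Graf v.~Bothmer \cite{BBvB} bound the number of variables that have to be adjoined to make the quotient rational. Their bounds are linear in the rank.
\end{itemize}

Call the sum of the numerical labels of a dominant weight its \emph{height}. This is the number of columns of its Young diagram. Our main result, Theorem \ref{tMain}, says:

\medskip
\emph{There is a constant $C$, independent of $G$, such that $\PP(V)/G$ and $V/G$ are rational for every faithful $G$-module $V$ having an irreducible summand of height at least $C$.}
\medskip

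For faithful modules of all the groups $\SL_n(\CC)$ and $\Sp_{2n}(\CC)$ at once, this reduces the rationality problem to highest weights of bounded height. The theorem applies to all Schur functors, and hence to moduli spaces of hypersurfaces in flag varieties as well as in projective spaces. For Young diagrams whose columns are neither very short nor very long, eight columns are enough (Theorem \ref{tColumns}). The constant $C$ is very large, and we say nothing about modules on which the centre does not act faithfully; see Remark \ref{rLimits}.

As in \cite{SB} and \cite{BvB2}, we look for a covariant which is affine-linear along a subspace $L\subset V$, with nondegenerate linear part. Section 2 explains why this suffices. In those papers linearity follows from a count of weights for a covariant of degree four, and nondegeneracy from a calculation. Our covariants have high degree, and both properties have other sources.

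In section 3 we embed a summand of $V$ in a tensor product of eight modules and antisymmetrize in each factor separately, as in Cayley's hyperdeterminant. This forces linearity along an osculating space of the highest weight orbit. In section 4 we show that these antisymmetrizations have almost no effect on the tensor powers of a random vector. The linear part of the covariant can then be evaluated by Laplace's method. Laplace's method is a known tool for tensor powers of a fixed representation (\cite{TZ}, \cite{FW}), and the properties of random tensors that we use are of the kind studied in \cite{HLW}. What we need is that all estimates are uniform in $G$ and $V$. Section 5 contains the rationality theorems.

\section{Linear fibrations defined by covariants}

Throughout, $G$ is $\SL(E)$ or $\Sp(E)$ with $N:=\dim E\ge 2$. We write $\fg$ for its Lie algebra and $Z$ for its centre, which is cyclic of order at most $N$. The irreducible module with highest weight $\lambda$ is $V(\lambda)$, and $\hgt(\lambda)$ is the height of $\lambda$. Quotients are understood birationally, as models of fields of invariants. We put
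\[
W:=\End(E),
\]
with $G$ acting by left multiplication.

\begin{proposition}\label{pCriterion}
Let $V$ be a $G$-module, $L\subset V$ a $Z$-stable subspace of dimension $N^2$, and $v\colon V\to W$ a homogeneous $G$-equivariant polynomial map. Assume:
\begin{itemize}
\item the restriction of $v$ to every coset $x+L$ is affine-linear;
\item for at least one coset this restriction is bijective.
\end{itemize}
Then $\PP(V)/G$ and $V/G$ are rational.
\end{proposition}

\begin{proof}
The cosets on which $v$ is bijective form a nonempty open set $U\subset V/L$, stable under $Z$ and under the scalars. If $V^0\subset V$ is the preimage of $U$, then $x\mapsto(x+L,\,v(x))$ is an isomorphism $V^0\simeq U\times W$.

Let $R\geq 1$ be the degree of $v$. The group $\Gamma=G\times\CC^*$ acts on $V$ with $V/\Gamma=\PP(V)/G$, and $v$ is $\Gamma$-equivariant if we set $(g,t)w=t^Rgw$. The kernel $A$ of this action on $W$ is a finite subgroup of $Z\times \CC^*$. The group $\bar\Gamma=\Gamma/A$ is $\GL(E)$ or $\mathrm{GSp}(E)$, and it acts freely on $\GL(E)\subset W$. The quotient is a point in the first case and an open subset of $\PP(\Lambda^2E^\vee)$ in the second. Since $\bar\Gamma$ is special \cite{Se}, the quotient map has a rational section. So there is a locally closed rational subvariety $\Sigma\subset W$ such that $\bar\Gamma\times\Sigma\to W$ is an open immersion.

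It follows that $\Gamma\times_A v^{-1}(\Sigma)$ is an open subset of $V$. The set $v^{-1}(\Sigma)\cap V^0\simeq U\times\Sigma$ is nonempty, open in $v^{-1}(\Sigma)$, and $A$-stable. Here $A$ acts trivially on $\Sigma$ and linearly on $V/L$. Hence $V/\Gamma$ is birational to $(V/L)/A\times\Sigma$. The quotient of a linear space by a finite abelian group is rational \cite{Fi}, so $\PP(V)/G$ is rational.

For $V/G$ use the same argument with $\Gamma=\bar\Gamma=G$ and $A=1$. The quotient of $\GL(E)$ is then $\CC^*$ or an open subset of $\Lambda^2E^\vee$.
\end{proof}

The subspace $L$ will be taken inside an osculating space of a highest weight orbit. Let $\mathcal U_k(\fg)$ be the part of order at most $k$ of the enveloping algebra.

\begin{lemma}\label{lOsculating}
Let $m\in V(\mu)$ be a highest weight vector and $1\le k\le\hgt(\mu)$. Then
\[
\dim\, \mathcal U_k(\fg)\,m\ \ge\ \binom{N-1+k}{k}.
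\]
\end{lemma}

\begin{proof}
Write $\mu=\mu_1+\dots+\mu_k$ with nonzero dominant $\mu_i$, and identify $m$ with the tensor product of highest weight vectors $m_i\in V(\mu_i)$. Every proper parabolic subalgebra of $\fg$ has codimension at least $N-1$. So there is a subspace $\mathfrak a\subset\fg$ of dimension $N-1$ which meets the stabilizer of each line $\CC m_i$ only in $0$.

Every affine function on $\mathfrak a$ is then the $1$-jet at $0$ of a function $X\mapsto\xi_i(e^Xm_i)$ with $\xi_i\in V(\mu_i)^\vee$. Multiplying $k$ such functions, we see that every monomial of degree at most $k$ is the lowest order term of a function $X\mapsto\xi(e^Xm)$ with $\xi\in V(\mu)^\vee$. Therefore the Taylor coefficients of order at most $k$ of the map $X\mapsto e^Xm$ on $\mathfrak a$ are linearly independent. They lie in $\mathcal U_k(\fg)m$.
\end{proof}

\section{A family of covariants}

Let $V=V_0\oplus\dots\oplus V_p$ be a faithful $G$-module with irreducible summands $V_j$, numbered so that $V_0=V(\lambda)$ has the largest height $h:=\hgt(\lambda)$. Suppose that we are given a decomposition
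\[
\lambda=\lambda_1+\dots+\lambda_8
\]
into nonzero dominant weights. Put $M_i=V(\lambda_i)$ and let $m_i\in M_i$ be a highest weight vector. We regard $V_0$ as the submodule of
\[
M=M_1\otimes\dots\otimes M_8
\]
generated by $m=m_1\otimes\dots\otimes m_8$. Since $\binom{N+2}{3}\ge N^2$, Lemma \ref{lOsculating} allows us to fix a subspace
\[
L\subset\mathcal U_3(\fg)\,m\subset V_0,\qquad \dim L=N^2 .
\]

For $r\ge 2$, the group $\mathfrak S_r^8$ acts on $M^{\otimes r}=M_1^{\otimes r}\otimes\dots\otimes M_8^{\otimes r}$. We define
\[
\cA:=\frac{1}{(r-1)!}\sum_{\sigma=(\sigma_1,\dots,\sigma_8)\in\mathfrak S_r^8}\mathrm{sgn}(\sigma_1)\cdots\mathrm{sgn}(\sigma_8)\,\sigma .
\]

\begin{lemma}\label{lAntisym}
The operator $\cA$ commutes with $G$. The expression $\cA(x_1\otimes\dots\otimes x_r)$ is symmetric in $x_1,\dots,x_r\in M$, and it vanishes if two of the $x_j$ lie in $L$.
\end{lemma}

\begin{proof}
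The first assertion is clear, and the second holds because $8$ is even. By the Leibniz rule, every element of $L$ is a sum of decomposable tensors whose $i$-th factor is $m_i$ for at least five values of $i$. Two such tensors have the factor $m_i$ in common for some $i$, and antisymmetrization in $M_i^{\otimes r}$ kills their product.
\end{proof}

Choose a Hermitian product on $E$ such that $K=G\cap\mathrm U(E)$ is a maximal compact subgroup, with Haar probability measure $dg$. Give $W$ the Hilbert-Schmidt product. Choose $K$-invariant Hermitian products, linear in the first argument, on $M_1,\dots,M_8$ and on $V_1,\dots,V_p$; those on the $M_i$ induce one on $V_0$. Let $\Pi$ be the orthogonal projection of $V_0$ onto $L$. Fix an orthonormal basis $(\ell_a)$ of $L$ and a linear isometry $\theta\colon L\to W$.

Let $\chi_j$ and $\chi_E$ be the characters by which $Z$ acts on $V_j$ and $E$. Since $V$ is faithful, the $\chi_j$ generate the character group of $Z$. So there are integers $r_1,\dots,r_p\ge0$ with sum at most $N$, and there is an integer $r$ in any prescribed set of $N$ consecutive integers, such that
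\begin{equation}\label{eCentre}
\chi_0^{\,r}\chi_1^{r_1}\cdots\chi_p^{r_p}=\chi_E .
\end{equation}
Finally choose unit vectors $f\in V_0$ and $f_j\in V_j$ for $j\ge1$. For $x=(x_0,\dots,x_p)\in V$ put
\[
v(x):=\sum_a\int_K\bigl\langle \cA\bigl((gx_0)^{\otimes r}\bigr),\,f^{\otimes(r-1)}\otimes \ell_a\bigr\rangle\prod_{j\ge1}\langle gx_j,f_j\rangle^{r_j}\; g^{-1}\theta(\ell_a)\,dg .
\]
For $g\in K$ define $B(g)\in\End(L)$ by
\[
\langle B(g)y,y'\rangle=\bigl\langle\cA\bigl((gf)^{\otimes(r-1)}\otimes gy\bigr),\,f^{\otimes(r-1)}\otimes y'\bigr\rangle ,
\]
and define a linear map $J(g)\colon L\to W$ by
\[
J(g):=\prod_{j\ge1}\langle gf_j,f_j\rangle^{r_j}\cdot g^{-1}\circ\theta\circ B(g).
\]
By \eqref{eCentre} we have $J(zg)=J(g)$ for $z\in Z$.

\begin{proposition}\label{pCovariant}
The map $v\colon V\to W$ is a homogeneous $G$-equivariant polynomial map, and it is affine-linear on every coset of $L$. Its linear part on the coset of $(f,f_1,\dots,f_p)$ is $r\Lambda$, where
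\[
\Lambda:=\int_KJ(g)\,dg .
\]
\end{proposition}

\begin{proof}
Clearly $v$ is a homogeneous polynomial map. It is $K$-equivariant by invariance of the Haar measure, hence $G$-equivariant because $K$ is Zariski dense in $G$. For $y\in L$, Lemma \ref{lAntisym} gives
\[
\cA\bigl((gx_0+gy)^{\otimes r}\bigr)=\cA\bigl((gx_0)^{\otimes r}\bigr)+r\,\cA\bigl((gx_0)^{\otimes(r-1)}\otimes gy\bigr).
\]
Inserting this in the definition of $v$ proves the remaining assertions.
\end{proof}

\section{Nondegeneracy}

We keep the notation of section 3 and put $u:=N+\log h$. In this section we assume that
\begin{equation}\label{eHyp}
\dim M_i\ge u^{5000}\qquad(i=1,\dots,8)
\end{equation}
and that $u$ is larger than a suitable absolute constant. We choose $r$ as in \eqref{eCentre} with $u^{40}\le r\le 2u^{40}$, and we set $\varepsilon:=r^{-30}$. All constants implied by $O(\cdot)$ are absolute, and $c$ denotes absolute positive constants, not always the same.

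The norm of a linear map is its operator norm. For elements of $K$ and of its Lie algebra it is taken on $E$. We shall use two elementary facts.
\begin{itemize}
\item
Each $V_j$ is a submodule of $E^{\otimes q}$ for some $q\le Nh$. So if $g,g'\in K$, then $g-g'$ has norm at most $Nh\|g-g'\|$ on $V_j$. Likewise an element $X$ of the Lie algebra of $K$ has norm at most $Nh\|X\|$ on $V_j$.
\item
The group $K$ lies in the unit ball of a real normed space of dimension $2N^2$. So for $0<\eta\le1$ it is covered by at most $(3/\eta)^{2N^2}$ closed balls of radius $\eta$ with centres in $K$. Each such ball therefore has Haar measure at least $(\eta/3)^{2N^2}$.
\end{itemize}
Let $D=\dim V_0$, and for $g\in K$ put
\[
\psi(g):=\frac{\tr(g|V_0)}{D},\qquad d(g):=\min_{z\in Z}\|g-z\| .
\]

\begin{lemma}\label{lCharacter}
\begin{enumerate}
\item[(a)] For all $g\in K$ one has $|\psi(g)|\le 1-cN^{-4}\min\bigl(1,h\,d(g)\bigr)^2$.
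\item[(b)] If $\delta\le 1/(10N)$ and $\|g-1\|\le\delta/h$, then $\psi(g)=1+O(N^2\delta^2)$ and $\mathrm{Im}\,\psi(g)=O(N^3\delta^3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume that $g$ lies in the standard maximal torus $T$. Choose a root $\alpha$ for which $\vartheta:=|\arg\alpha(g)|\in[0,\pi]$ is largest. The quotient of any two eigenvalues of $g$ on $E$ is $1$ or the value of a root. Since the eigenvalues have product $1$, and occur in inverse pairs in the symplectic case, it follows that $d(g)\le2\vartheta$.

Use the standard scalar product on weights, for which $(\alpha,\alpha)\le4$ and $(\lambda,\lambda)\ge h^2/2$. Taking the trace of the Casimir operator shows that the mean value of $\langle\mu,\alpha^\vee\rangle^2$ over the $D$ weights $\mu$ of $V_0$ is
\[
\frac{4\,(\lambda,\lambda+2\rho)}{(\alpha,\alpha)\dim G}\ \ge\ \frac{h^2}{2N^2},
\]
where $\rho$ is half the sum of the positive roots. Since $|\langle\mu,\alpha^\vee\rangle|\le2h$ for all $\mu$, a proportion of at least $1/(16N^2)$ of the weights satisfies $|\langle\mu,\alpha^\vee\rangle|\ge h/(2N)$.

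Decompose $V_0$ into irreducible modules for the group generated by $T$ and the $\SL_2$ belonging to $\alpha$. On a summand of dimension $k+1$, the trace of $g$ has absolute value
\[
|1+e^{i\vartheta}+\dots+e^{ik\vartheta}|\le(k+1)\bigl(1-c\min(1,k\vartheta)^2\bigr).
\]
The summands with $k\ge h/(2N)$ have total dimension at least $D/(16N^2)$. This proves (a).

(b) We can write $g=e^X$ with $X$ in the Lie algebra of $K$ and $\|X\|\le2\delta/h$. The eigenvalues of $X$ on $V_0$ are purely imaginary, have sum $0$, and have absolute value at most $2N\delta$. Now expand the exponential.
\end{proof}

Next we choose the vector $f$. For a subset $\emptyset\ne S\subsetneq\{1,\dots,8\}$ with complement $S'$, a tensor $x\in M$ defines a linear map
\[
F_S(x)\colon\bigotimes_{i\in S'}M_i^\vee\to\bigotimes_{i\in S}M_i .
\]
We put $\varphi(g):=\langle gf,f\rangle$.

\begin{lemma}\label{lRandom}
There is a unit vector $f\in V_0$ such that
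\begin{enumerate}
\item[(a)] $|\varphi(g)-\psi(g)|\le\varepsilon$ and $\|\Pi gf\|\le\varepsilon$ for all $g\in K$;
\item[(b)] $\|F_S(f)\|\le\varepsilon$ for all $\emptyset\ne S\subsetneq\{1,\dots,8\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be uniformly distributed on the unit sphere of $V_0$. By Weyl's dimension formula and \eqref{eHyp}, every $V(\sum_{i\in S}\lambda_i)$ with $S\neq\emptyset$ has dimension at least $u^{5000}$. In particular $D\ge u^{5000}$.

(a) We use L\'evy's inequality \cite{Le}: a real $1$-Lipschitz function on the unit sphere of $\CC^D$ differs from its mean by more than $s$ with probability at most $2\exp(-cDs^2)$. For fixed $g$, the functions $\langle gf,f\rangle$ and $\langle gf,\ell_a\rangle$ of $f$ are $2$-Lipschitz, with means $\psi(g)$ and $0$. So each of them differs from its mean by more than $\varepsilon/(10N)$ with probability at most
\[
4\exp(-cD\varepsilon^2/N^2)\le\exp(-u^{2500}).
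\]
Cover $K$ by $\exp(O(u^3))$ balls of radius $\varepsilon/(10N^2h)$. With probability greater than $3/4$, none of these deviations occurs at any of the centres. When $g$ moves from the centre of a ball to another point of it, the quantities $\varphi(g)$, $\psi(g)$ and $\langle gf,\ell_a\rangle$ change by at most $\varepsilon/(10N)$. This gives (a).

(b) Let $d_S$ be the dimension of $V(\sum_{i\in S}\lambda_i)$. Let $s_S$ be the operator on $M\otimes M$ which exchanges the two copies of $M_i$ for all $i\in S$. Then
\[
\|F_S(f)\|^4\le\tr\bigl((F_S(f)F_S(f)^*)^2\bigr)=\langle s_S(f\otimes f),f\otimes f\rangle .
\]
If $P$ is the orthogonal projection of $M$ onto $V_0$, the mean of the orthogonal projection onto the line through $f\otimes f$ is $(1+s_Ss_{S'})(P\otimes P)/(D(D+1))$. So the mean of the right hand side above is
\[
\frac{\tr\bigl(s_S(P\otimes P)\bigr)+\tr\bigl(s_{S'}(P\otimes P)\bigr)}{D(D+1)} .
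\]
Now $\tr(s_S(P\otimes P))=\tr(P_S^2)$, where $P_S$ is the partial trace of $P$ over the factors in $S'$. The operator $P_S$ commutes with $K$ and has trace $D$. It is supported on the irreducible module $V(\sum_{i\in S}\lambda_i)$, because $V_0\subset V(\sum_{i\in S}\lambda_i)\otimes V(\sum_{i\in S'}\lambda_i)$. By Schur's lemma $\tr(P_S^2)=D^2/d_S$.

Hence the mean of $\|F_S(f)\|^4$ is at most $1/d_S+1/d_{S'}\le2u^{-5000}$. Since $\varepsilon^{-4}=O(u^{4800})$, Markov's inequality shows that (b) holds with probability greater than $3/4$.
\end{proof}

From now on $f$ is as in Lemma \ref{lRandom}. Put $\beta(g):=\max(|\varphi(g)|,\tfrac12)$. It is important that the error in the next lemma, like the main term, decays exponentially in $r$ away from the centre.

\begin{lemma}\label{lGram}
For all $g\in K$,
\[
\bigl\|B(g)-\varphi(g)^{r-1}\,\Pi g|_L\bigr\|\le\frac{\beta(g)^r}{r}.
\]
\end{lemma}

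\begin{proof}
Let $y,y'\in L$ be unit vectors, and write $\varphi$, $\beta$ for $\varphi(g)$, $\beta(g)$. The number $(r-1)!\,\langle B(g)y,y'\rangle$ is a sum of terms indexed by $\sigma\in\mathfrak S_r^8$. Up to sign, the term of $\sigma$ is a complete contraction of tensors along the following bipartite graph. There are $r$ left vertices carrying $gf,\dots,gf,gy$, and $r$ right vertices carrying the conjugates of $f,\dots,f,y'$. For each $i$ and $j$ an edge joins the left vertex $j$ to the right vertex $\sigma_i(j)$ and contracts their factors in $M_i$. Let $k=k(\sigma)$ be the number of $j$ for which $\sigma_1(j),\dots,\sigma_8(j)$ are not all equal. Then $k=0$ or $k\ge2$.

The terms with $k=0$ have sign $+1$. Their contribution to $\langle B(g)y,y'\rangle$ is
\[
\varphi^{r-1}\langle gy,y'\rangle+(r-1)\varphi^{r-2}\langle gy,f\rangle\langle gf,y'\rangle .
\]
By Lemma \ref{lRandom}(a), the second summand is at most $4r\varepsilon^2\beta^r$ in absolute value.

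Now let $k\ge2$. The graph has $r-k$ connected components with two vertices. Each contributes a scalar product of unit vectors, and at least $r-k-2$ of them contribute $\varphi$. The rest $H$ of the graph has $2k$ vertices, and each of them has at least two distinct neighbours. We claim that the contraction along $H$ is at most $\varepsilon^{k/3}$ in absolute value.

Order the vertices of $H$ linearly. View the tensor at a vertex as a linear map from the factors joined to earlier vertices to the factors joined to later ones. The contraction is the composition of these $2k$ maps, each tensored with an identity. All of them have norm at most $1$. If a vertex carries $gf$ or $\bar f$ and has both an earlier and a later neighbour, its map has norm at most $\varepsilon$. This follows from Lemma \ref{lRandom}(b), as $g$ acts unitarily on each $M_i$. At least $2k-2\ge k$ vertices of $H$ carry $gf$ or $\bar f$. In a random order, each of them lies between two given neighbours with probability $1/3$. So in some order at least $k/3$ of the maps have norm at most $\varepsilon$, and the claim follows.

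There are at most $r!\binom rk(k!)^7\le r!\,r^{8k}$ elements $\sigma$ with $k(\sigma)=k$. Indeed, once $\sigma_1$ and the $k$ exceptional values of $j$ are chosen, each $\sigma_1^{-1}\sigma_i$ is a permutation of these values. So the terms with $k\ge2$ contribute at most
\[
r\sum_{k\ge2}r^{8k}\varepsilon^{k/3}\beta^{r-k-2}\le4r\beta^r\sum_{k\ge2}(2r^{-2})^k\le32\,r^{-3}\beta^r .
\]
Since $r$ is large, $4r\varepsilon^2+32r^{-3}\le 1/r$.
\end{proof}

\begin{proposition}\label{pNondegenerate}
The map $\Lambda\colon L\to W$ is bijective.
\end{proposition}

\begin{proof}
Put $\delta=u^{-15}$ and
\[
\Omega=\{g\in K: d(g)\le\delta/h\},\qquad I=\int_\Omega|\psi(g)|^{r-1}dg .
\]
On the ball of radius $\eta=1/(rNh)$ about $1$, which is contained in $\Omega$, we have $|\psi|\ge1-1/r$. Therefore
\begin{equation}\label{eLower}
I\ge\tfrac13(\eta/3)^{2N^2}\ge\exp(-u^4).
\end{equation}

Suppose first that $\|g-1\|\le\delta/h$. By Lemma \ref{lCharacter}(b), $\psi(g)$ is close to $1$, and the argument of $\psi(g)^{r-1}$ is $O(rN^3\delta^3)=O(u^{-2})$. Together with Lemma \ref{lRandom}(a) this yields
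\[
\varphi(g)^{r-1}=|\psi(g)|^{r-1}\bigl(1+O(u^{-2})\bigr),\qquad \beta(g)=|\varphi(g)| .
\]
On every $V_j$, and on $W$, the operator $g-1$ has norm at most $N\delta$. As $\sum r_j\le N$, each of $\prod_j\langle gf_j,f_j\rangle^{r_j}$, $\Pi g|_L$ and $g^{-1}|_W$ differs from the identity by $O(N^2\delta)$. So Lemma \ref{lGram} gives
\begin{equation}\label{eInside}
\bigl\|J(g)-|\psi(g)|^{r-1}\theta\bigr\|=O(u^{-2})\,|\psi(g)|^{r-1}.
\end{equation}
Both $J$ and $|\psi|$ are invariant under $Z$, so \eqref{eInside} holds on all of $\Omega$.

If $g\notin\Omega$, then Lemmas \ref{lCharacter}(a) and \ref{lRandom}(a) show that $\beta(g)\le1-cu^{-34}$. By Lemma \ref{lGram},
\begin{equation}\label{eOutside}
\|J(g)\|\le2\beta(g)^{r-1}\le2\exp(-cu^{6}).
\end{equation}
Integrating \eqref{eInside} and \eqref{eOutside} and comparing with \eqref{eLower}, we obtain $\|\Lambda-I\theta\|\le I/2$ for large $u$. Since $\theta$ is an isometry of $L$ onto $W$, the map $\Lambda$ is bijective.
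\end{proof}

\section{Applications to rationality}

Propositions \ref{pCriterion}, \ref{pCovariant} and \ref{pNondegenerate} combine to give the following criterion.

\begin{proposition}\label{pFactorization}
There is an absolute constant $u_0$ with the following property. Let $V$ be a faithful $G$-module and $V(\lambda)$ a summand of largest height. Assume that $u=N+\log\hgt(\lambda)$ is at least $u_0$, and that $\lambda$ is a sum of eight dominant weights $\lambda_i$ with $\dim V(\lambda_i)\ge u^{5000}$. Then $\PP(V)/G$ and $V/G$ are rational. \qed
\end{proposition}

\begin{theorem}\label{tMain}
There is an absolute constant $C$ such that the following holds for all $n$. Let $G$ be $\SL_n(\CC)$ or $\Sp_{2n}(\CC)$, and let $V$ be a faithful finite-dimensional $G$-module with an irreducible summand of height at least $C$. Then $\PP(V)/G$ and $V/G$ are rational.
\end{theorem}

\begin{proof}
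Let $V(\lambda)$ be a summand of largest height $h\ge C$. Write $\lambda$ as a sum of eight dominant weights $\lambda_i$, each of height at least $k=\lfloor h/8\rfloor$. By Lemma \ref{lOsculating},
\[
\dim V(\lambda_i)\ge\binom{N-1+k}{k}.
\]
The right hand side is at least $k+1\ge h/8$. It increases with $k$, so it is also at least $N^{10000}/10000!$ once $k\ge10000$. Taking the geometric mean of these two bounds, we get
\[
\dim V(\lambda_i)\ge c\sqrt h\,N^{5000}
\]
with an absolute constant $c>0$. On the other hand $\log h\le u\le N(1+\log h)$. If $C$ is large enough, then $c\sqrt h\ge(1+\log h)^{5000}$ and $\log h\ge u_0$ for all $h\ge C$. So Proposition \ref{pFactorization} applies.
\end{proof}

In particular, for a group of rank $\ell$ there are at most $(\ell+1)^C$ faithful irreducible modules whose quotient could fail to be rational.

\begin{example}
An irreducible module is faithful precisely when the number of boxes of its Young diagram is prime to the order of $Z$. So Theorem \ref{tMain} proves the rationality of the following spaces.
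\begin{itemize}
\item
The moduli space of hypersurfaces of degree $d$ in $\PP^{n-1}$, for all $d\ge C$ and all $n$ prime to $d$.
\item
More generally, the quotient by $G$ of the complete linear system of a line bundle on any flag variety of $G$, if its weight is dominant, has height at least $C$, and has a number of boxes prime to $|Z|$.
\item
The spaces of mixed tensors $\PP(V(a,b))/\SL_3(\CC)$ of \cite{BvB1}, for $a\not\equiv b\pmod 3$ and $a+b\ge C$.
\end{itemize}
\end{example}

Proposition \ref{pFactorization} also reaches weights of small height. Let $\omega_k$ be the highest weight of $\Lambda^k\CC^n$.

\begin{theorem}\label{tColumns}
There is an absolute constant $C'$ such that the following holds. Let $V(\lambda)$ be a faithful irreducible $\SL_n(\CC)$-module, $\lambda=\sum a_k\omega_k$, and suppose that
\[
\sum_{C'\le k\le n-C'}a_k\ \ge\ 8 .
\]
Then $\PP(V(\lambda))/\SL_n(\CC)$ is rational. In particular, the moduli space of hypersurfaces of degree $d\ge8$ in $\mathrm{Grass}(k,\CC^n)$ is rational whenever $C'\le k\le n-C'$ and $dk$ is prime to $n$.
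\end{theorem}

\begin{proof}
By Theorem \ref{tMain} we may assume that $\hgt(\lambda)<C$. Since $n\ge2C'$, we have $u_0\le u\le2n$ if $C'$ is a large enough integer. Write $\lambda=\lambda_1+\dots+\lambda_8$ so that each $\lambda_i$ contains some $\omega_k$ with $C'\le k\le n-C'$. Then, for large $C'$,
\[
\dim V(\lambda_i)\ge\binom n{C'}\ge\Bigl(\frac n{C'}\Bigr)^{5000}2^{\,C'-5000}\ge(2n)^{5000}.
\]
Now apply Proposition \ref{pFactorization}.
\end{proof}

\begin{remark}
Even for forms of a fixed odd degree $d$, the count of weights used in \cite{SB} and \cite{BvB2} cannot replace Lemma \ref{lAntisym} when $n$ is large. Let $\Sym^d\CC^n\to\CC^n$ be a nonzero covariant of degree $r$. By the symbolic method it is a combination of monomials with $k=(rd-1)/n$ brackets and one free letter. If two of the other $r-1$ letters occupy the same $d$ brackets, the monomial represents zero, because $d$ is odd. Hence $r-1\le\binom kd$, and $k$ tends to infinity with $n$. (For invariants this phenomenon appears in \cite{BI}.) But the weights force linearity along $x^j\,\Sym^{d-j}\CC^n$ only if $2j>k$.
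\end{remark}

\begin{remark}\label{rLimits}
We have made no attempt to optimize the constants, and the proof gives very large values for $C$ and $C'$. It does not cover exterior powers or forms of small degree, and so decides none of the fifteen degrees left open in \cite{BvBK}. Faithfulness is also essential to the method. If a nontrivial element of $Z$ acts trivially on $V$, there is no nonzero covariant $V\to W$. For such modules the stable rationality of $\PP(V)/G$ is already a different problem, which for $\mathrm{PGL}_n(\CC)$ is the problem of the centre of the generic division algebra.
\end{remark}

\end{document}
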